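\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\q}{\mathfrak q}
\newcommand{\gl}{\mathfrak{gl}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\GL}{GL}
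\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Griff}{Griff}

\begin{document}

\title{Completed cohomology and arithmetic diagonal cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In a $p$-adic tower of Shimura varieties for $U(n-1,1)\times U(n,1)$, we show that one non-zero Abel--Jacobi class of the diagonal cycle, at a generic maximal ideal of the Hecke algebra, forces non-vanishing on a positive proportion of the cohomology. For every $n\geq2$ this gives towers over a fixed CM field in which the diagonal cycle is non-trivial for a positive proportion of the Rankin--Selberg motives, counted with multiplicity, and in which the rank of the Griffiths group grows at least linearly with the degree.
\end{abstract}

\maketitle

\section{INTRODUCTION}

Let $F$ be a CM field whose maximal totally real subfield $F^+$ has degree $f\geq2$, and let $n\geq2$. Let $V$ be a hermitian space over $F$ of dimension $n$, of signature $(n-1,1)$ at one real place and positive definite at the others. Put $V^\sharp=V\oplus Fe$, with $e$ of length $1$. We regard
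\[G=U(V)\times U(V^\sharp),\qquad H=U(V)\]
as groups over $\Q$, with $H$ embedded diagonally. Their dimensions enter through
\[N=\dim H=fn^2,\qquad d=\dim G/H=f(n+1)^2,\qquad s=\dim G=N+d.\]
Fix a prime $p$ that splits completely in $F$, an isomorphism $\overline\Q_p\cong\mathbb C$, and tame levels $K_H^p\subset K^p$ for $H$ and $G$, with $K^pG(\Z_p)$ neat. Let $K_m\subset G(\Z_p)$ and $J_m\subset H(\Z_p)$ be the principal congruence subgroups of level $p^m$. The Shimura variety $X_m$ of $G$ of level $K^pK_m$ is smooth and projective over $F$, of dimension $2n-1$. The Shimura variety of $H$ of level $K_H^pJ_m$ maps to it, and defines the \emph{arithmetic diagonal cycle}
\[\Delta_m\in\mathrm{CH}^n(X_m).\]

The middle cohomology of $X_m$ contains the Rankin--Selberg motives of conjugate self-dual cuspidal representations $\Pi=\Pi_n\boxtimes\Pi_{n+1}$ of $\GL_n(\mathbb A_F)\times\GL_{n+1}(\mathbb A_F)$. The arithmetic Gan--Gross--Prasad conjecture (\cite[\S27]{GGP}, \cite{RSZ}) predicts that, subject to local conditions, the diagonal cycle has a non-zero $\Pi$-component exactly when $L'(\frac12,\Pi)\ne0$. The $p$-adic Abel--Jacobi map is conjectured to detect this component, and most central zeros of odd order are expected to be simple. This leads to the following problem.

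\begin{prob}\label{problem}
Show, in every rank, that the Abel--Jacobi class of the arithmetic diagonal cycle is non-zero for a positive proportion of a full family of representations $\Pi$.
\end{prob}

We solve it for families of $p$-power level, where each $\Pi$ is weighted by its contribution to cohomology. Write $b(X_m)$ for the sum of the Betti numbers of $X_m$, and $\Griff^n$ for the group of homologically trivial cycles of codimension $n$ modulo algebraic equivalence.

\begin{thm}\label{A}
Let $n\geq2$ and suppose that $F$ is Galois over $\Q$. For all but finitely many primes $p$ that split completely in $F$, there are $V$, $K^p$, $K_H^p$ and $c>0$ such that, for all large $m$:
\begin{itemize}
\item[$(a)$] the cuspidal $\Pi$ at which the $p$-adic Abel--Jacobi class of $\Delta_m$ has a non-zero component contribute at least $c\,b(X_m)$ dimensions to the cohomology of $X_m$;
\item[$(b)$] the cycles defined over $F$ span a subgroup of $\Griff^n(X_{m,\overline F})$ of rank at least $c\deg(X_m/X_0)$.
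\end{itemize}
\end{thm}

This comes from a statement about arbitrary $V$ and tame level. Let $k$ be a finite field of characteristic $p$, let $\cO$ be its ring of Witt vectors, and put $E=\cO[1/p]$. Consider the spherical Hecke algebra of $G$ over $\cO$, away from $p$ and a finite set of bad primes. Let $\m$ be a maximal ideal with residue field $k$ that occurs in the cohomology of the tower. We call $\m$ \emph{generic} if
\begin{itemize}
\item[(G1)] $H^i(X_{m,\overline F},k)_\m=0$ for all $i\neq2n-1$ and all $m\geq0$;
\item[(G2)] the tensor product of the two residual Galois representations attached to $\m$, of dimensions $n$ and $n+1$, is absolutely irreducible.
\end{itemize}
Put $M_m=H^{2n-1}(X_{m,\overline F},\cO(n))_\m$. By (G1), the cycle class in continuous \'etale cohomology gives a map
\[\AJ_\m:\mathrm{CH}^n(X_m)\longrightarrow H^{2n}(X_m,\cO(n))_\m=H^1(F,M_m).\]
The space $M_m\otimes\overline\Q_p$ is a sum of eigenspaces $M_m[\Pi]$. Let $\mathcal N_m$ be the set of $\Pi$ for which $\AJ_\m(\Delta_m)$ has a non-zero component in $H^1(F,M_m[\Pi])$.

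\begin{thm}\label{B}
Assume that $p$ is larger than a constant depending only on $n$, that $\m$ is generic, and that $\AJ_\m(\Delta_{m_0})\ne0$ for one $m_0\geq0$. Then there is $c>0$ such that, for all large $m$:
\begin{itemize}
\item[$(a)$] $\#\mathcal N_m\geq c\,p^{md}$;
\item[$(b)$] $\sum_{\Pi\in\mathcal N_m}\dim M_m[\Pi]\geq c\,b(X_m)$;
\item[$(c)$] the homologically trivial combinations of translates of $\Delta_m$ by Hecke operators and by $K_1$ span a subgroup of $\Griff^n(X_{m,\overline F})$ of rank at least $c\,p^{ms}$.
\end{itemize}
\end{thm}

The constant $c$ is not explicit, and we do not prove the expected density one. We also prove nothing about the derivatives $L'(\frac12,\Pi)$ themselves.

For $n=1$ the diagonal cycles are Heegner points, and their non-vanishing in anticyclotomic towers is the theorem of Cornut and Vatsal \cite{Co,Va}. In higher rank, non-vanishing of the diagonal class is the hypothesis of the Selmer rank one theorem of Liu, Tian, Xiao, Zhang and Zhu \cite[Theorem 1.1.9]{LTXZZ}. Their first reciprocity law produces individual non-zero classes, and it is the input for Theorem \ref{A}. Disegni and Zhang \cite{DZ} deduce non-vanishing from a simple zero of a $p$-adic $L$-function, under local hypotheses. For triple products of curves there are non-vanishing theorems of Kerr, Li, Qiu and Yang \cite{KLQY}, and, in families, of Shnidman and Sweeting \cite{SS}. Schoen \cite{Sch} obtained Griffiths groups of infinite rank over $\overline\Q$ by letting the field of definition grow. We know of no result in the literature that gives a positive proportion in Problem \ref{problem} for general $n$.

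The main step is an estimate for Iwasawa modules. The completed homology $M=\varprojlim M_m$ is free over $\Lambda=\cO[[K_1]]$, and the diagonal cycles give a non-zero element $u$ of the coinvariants $M_{J_1}$. The danger is that $u$ is supported on a thin part of the spectrum of the Hecke algebra. We rule this out in Theorem \ref{estimate}: there are $d$ Hecke operators such that, modulo $p$, a non-zero polynomial of degree $L$ in them raises the order of a non-zero element of $M_{J_1}$ by $O(L)$ at most.

Two points need work. First, the leading terms of Hecke operators on $M/p$ are not explicit. We compare them with those of Casimir elements, which act through the rigid Hecke algebra by \cite{DPS,PQ}. The leading terms of Casimir elements in distribution algebras were used by Sorgdrager \cite{Sor} to bound Gelfand--Kirillov dimensions for $\GL_2$; see \cite{BHHMS,DL,ZH} for bounds modulo $p$ in that case. We use his idea in \S\ref{s:casimir} and \S\ref{s:fibre}. The result of the comparison is that the leading terms of our Hecke operators are algebraic over the coefficients of $\tr(\xi+t\xi^{(p)})^i$. These are the integrals of Mishchenko and Fomenko \cite{MF}, with the shift vector replaced by the Frobenius twist of the variable. Second, passing to $M_{J_1}$ restricts leading terms to a linear subspace $\h^\perp$ of large codimension, where they could vanish. In \S\ref{s:pencils} we show that the integrals remain independent on $\h^\perp$.

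The estimate is proved in \S\ref{s:symbols}, Theorem \ref{B} in \S\ref{s:cycles}, and Theorem \ref{A} in \S\ref{s:exist}. We use the results of \cite{LTXZZ} as published. Their proofs, and hence ours, rely on the endoscopic classification for unitary groups and on work of Kisin, Shin and Zhu.

\section{PRELIMINARY}

\subsection{Notation}
We identify $G(\Z_p)$ with the product of $f$ copies of $\GL_n(\Z_p)\times\GL_{n+1}(\Z_p)$, in such a way that $H(\Z_p)$ is embedded by $h\mapsto(h,\mathrm{diag}(h,1))$. A \emph{factor} is one of these $2f$ general linear groups. The Lie algebras are $\g$ and $\h$. Always $p>n+1$. For a square matrix $x$ of size $n+1$, its upper left block of size $n$ is $x^\flat$. For a matrix $x$ in characteristic $p$, the matrix of $p$-th powers of its entries is $x^{(p)}$. The letter $C$ denotes constants that may change from line to line.

\subsection{Iwasawa algebras and distribution algebras}
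We refer to \cite{DDMS,LvO,ST} for the facts in this subsection. The group $K_1$ is uniform. As an ordered basis we take the elements $g_{ij}=\exp(pE_{ij})$ of each factor, first the lower triangular ones, then the diagonal ones, then the upper triangular ones. Put $b_{ij}=g_{ij}-1$. Every element of $\Lambda$ is uniquely a sum $\sum a_\alpha b^\alpha$. If $\n$ is the maximal ideal of $\Lambda$, then $\n^j$ is defined by the conditions $v_p(a_\alpha)+|\alpha|\geq j$. The Rees ring $\bigoplus\n^j$ is Noetherian.

Let $\Omega=\Lambda/p$. Its $\n$-adic order is a valuation $v$, and
\[S:=\gr\Omega=k[\xi]\]
is a polynomial ring in $s$ variables. The variables $\xi_{ij}$ are the symbols of the $b_{ij}$, and they form one square matrix for each factor. The characteristic variety $\Ch(Y)$ of a finitely generated $\Omega$-module $Y$ is the support of $\gr Y$ for any good filtration. Its dimension is the \emph{dimension} of $Y$.

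Let $I_H$ be the augmentation ideal of $J_1$. A basis of the first congruence subgroup in the factors $\GL_{n+1}$, followed by a basis of $J_1$, is another ordered basis of $K_1$. It shows that
\begin{equation}\label{hperp}
\gr(\Omega/\Omega I_H)=k[\h^\perp],
\end{equation}
where $\h^\perp$ is the linear subspace given by $\xi'=-\xi^\flat$ for each of the $f$ pairs $(\xi',\xi)$ of matrices of sizes $n$ and $n+1$.

For an integer $A>p$, let $D_A$ be the completion of $\Lambda[1/p]$ for the valuation
\[w_A\Big(\sum a_\alpha b^\alpha\Big)=\min_\alpha\big(Av_p(a_\alpha)+|\alpha|\big).\]
Its graded ring is $S[\varepsilon^{\pm1}]$, where $\varepsilon$ is the symbol of $p$. The algebra $D_A$ contains $U(\g)$ and acts continuously on every algebraic representation of $G$.

\begin{lem}\label{small}
\begin{itemize}
\item[$(a)$] If $\mu\in\Lambda$ kills all polynomial representations of degree at most $\kappa$, then $\mu\in\n^{\lceil\kappa/2\rceil}$.
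\item[$(b)$] If $\mu\in D_A$ kills all polynomial representations, then $\mu=0$.
\end{itemize}
\end{lem}

\begin{proof}
Write $g=\prod g_{ij}^{x_{ij}}=1+pX$. The coefficients of $\mu$ are $a_\alpha=\mu\big(\binom x\alpha\big)$. Let $\mathcal S_h$ be the set of series $\sum c_\beta X^\beta$ with $v_p(c_\beta)\geq\max(0,(|\beta|-h)/2)$, so that $\mathcal S_h\mathcal S_{h'}\subset\mathcal S_{h+h'}$. By Gauss decomposition, $px_{ij}$ for $i\ne j$, and $\exp(px_{ii})-1$, are power series over $\Z$ in the entries of $pX$, without constant term. Hence every $x_{ij}$ lies in $\mathcal S_1$, and $\alpha!\binom x\alpha\in\mathcal S_{|\alpha|}$.

In $(a)$ the measure $\mu$ kills the polynomials in $X$ of degree at most $\kappa$. Therefore
\[v_p(a_\alpha)\geq(\kappa-|\alpha|)/2-v_p(\alpha!)\geq\kappa/2-|\alpha|.\]
For $(b)$, note that $b_{ij}^p$ acts on $\cO\langle X\rangle$ by an operator divisible by $p$. As $A>p$, the element $\mu$ is a continuous functional on $E\langle X\rangle$. It kills polynomials, so it kills every $\binom x\alpha$.
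\end{proof}

\subsection{Casimir elements}\label{s:casimir}
Fix a factor $\GL_r$ and let $\xi$ be its matrix of variables. For $1\leq i\leq r$ define $\phi_{i,j}\in S$ by
\[\tr\big(\xi+t\xi^{(p)}\big)^i=\sum_{j=0}^i\phi_{i,j}\,t^j.\]
Let $\cF$ be the collection of the $\phi_{i,j}$ with $0\le j<i\le r$, taken over all factors. It has $d$ members.

The \emph{Casimir elements} of the factor are the central elements
\[c_i=\sum_{j_1,\dots,j_i}\log g_{j_1j_2}\log g_{j_2j_3}\cdots\log g_{j_ij_1}\in U(\g),\qquad 1\le i\le r.\]
Take $A=A_\nu:=p^\nu(p-1)$ with $\nu\geq1$. In the series $\log(1+b)$, the terms of least valuation are those of degrees $p^\nu$ and $p^{\nu+1}$. It follows that the valuation and the symbol of $c_i$ are
\begin{equation}\label{symbol}
w_A(c_i)=i(p^\nu-\nu A),\qquad \sigma_A(c_i)=\varepsilon^{-\nu i}\sum_{j=0}^i\varepsilon^{-j}\phi_{i,j}^{\,p^\nu}.
\end{equation}

\subsection{Change of filtration}
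Let $Z_1,\dots,Z_q$ be central variables with rational weights $\lambda_1,\dots,\lambda_q\geq0$. Let $Y$ be a $\Lambda[Z]$-module without $p$-torsion, generated by $e_1,\dots,e_a$. Put
\[\Fil^tY=\sum_{l}\ \sum_{j+\lambda\cdot\alpha\geq t}\n^jZ^\alpha e_l,\qquad \Fil_A^t=\sum_{i\in\Z}p^i\Fil^{t-Ai}Y\subset Y[1/p].\]
Give $Y/p$ the quotient filtration.

\begin{lem}\label{stable}
For all large $A$ we have $\gr_A(Y[1/p])=\gr(Y/p)[\varepsilon^{\pm1}]$ as modules over $S[Z,\varepsilon^{\pm1}]$.
\end{lem}

\begin{proof}
The Rees ring of $\Lambda[Z]$ is Noetherian. So there is $C$ with $\Fil^tY\cap pY\subset p\Fil^{t-C}Y$ for all $t$. Take $A>C$. Then
\begin{equation}\label{absorb}
x\in\Fil^{t-Ai}Y\cap pY\quad\Longrightarrow\quad p^ix\in p^{i+1}\Fil^{>t-A(i+1)}Y.
\end{equation}
This shows that $\varepsilon^ix\mapsto p^ix$ is a well-defined surjection from $\gr(Y/p)[\varepsilon^{\pm1}]$ to $\gr_A(Y[1/p])$.

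Suppose that $x=\sum_{i\geq j}p^ix_i$, with $x_i\in\Fil^{t-Ai}Y$, lies in $\Fil_A^{>t}$. Write $x=\sum p^ix_i'$ with $x'_i\in\Fil^{>t-Ai}Y$. Since $x\in p^jY$, we can use \eqref{absorb} to remove the terms with $i<j$ one at a time. Then $x_j\equiv x_j'\pmod p$, so the class of $x_j$ in $\gr(Y/p)$ is zero. Subtracting $p^jx_j$ and repeating proves injectivity.
\end{proof}

\subsection{Algebras of Sen type}
For a representation $W$ of $G$, the ring $\Mat_a(\Lambda)$ acts on $W^a$.

\begin{defn}\label{sen}
Let $a\ge1$, and let $\T\subset\Mat_a(\Lambda)$ be the image of a continuous homomorphism from a power series ring $\cO[[Y_1,\dots,Y_q]]$. Write $y_i$ for the image of $Y_i$ and $\m_\T$ for the maximal ideal. We say that $\T$ is \emph{of Sen type} if:
\begin{itemize}
\item[(1)] for each irreducible algebraic representation $W$ of $G$ over $\overline\Q_p$, the action of $\T$ on $W^a$ is diagonalizable;
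\item[(2)] for each Casimir element $c$ there is a series $\Phi_c\in E[[Y_1,\dots,Y_q]]$, convergent on the open unit polydisc, such that $\Phi_c(y)$ and $c$ have the same action on every $W^a$.
\end{itemize}
\end{defn}

The ideal $\m_\T$ acts nilpotently on $(\Lambda/\n)^a$, so
\begin{equation}\label{nilp}
\m_\T^{\,a}\subset\Mat_a(\n).
\end{equation}
Hence $\Phi_c(y)$ converges in $\Mat_a(D_A)$ for every $A$. Lemma \ref{small}$(b)$ gives
\begin{equation}\label{identity}
\Phi_c(y)=c\cdot 1\quad\text{in }\Mat_a(D_A).
\end{equation}

\section{FROBENIUS PENCILS}\label{s:pencils}

\subsection{Nilpotent pencils}
The next proof is modelled on the isotropy of the global nilpotent cone \cite{Lau}.

\begin{lem}\label{cone}
The variety of $\xi\in\gl_r(\overline k)$ such that $\xi+t\xi^{(p)}$ is nilpotent for all $t$ has dimension at most $r(r-1)/2$.
\end{lem}

\begin{proof}
Let $\psi$ be a nilpotent matrix over a field with a given space of derivations. Choose $g$ such that $g^{-1}\psi g$ is strictly upper triangular, and define the $1$-form
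\[\theta(\psi)=\tr(\psi\cdot dg\cdot g^{-1}).\]
This does not change when $g$ is multiplied on the right by an upper triangular matrix or by a constant matrix. By the Bruhat decomposition it is independent of $g$.

The space $[\gl_r,\psi]$ carries the symplectic form $\omega_\psi([u,\psi],[u',\psi])=\tr(\psi[u,u'])$. Take $g$ such that $g^{-1}\psi g$ is in Jordan form. Then $D\psi=[Dg\cdot g^{-1},\psi]$ for every derivation $D$, and
\begin{equation}\label{kks}
d\theta(\psi)(D,D')=-\omega_\psi(D\psi,D'\psi).
\end{equation}

Now let $\xi\in\gl_r(K)$ be the generic point of an irreducible component of our variety. Let $T$ be the space of $\overline k$-derivations of $K$. Its dimension is that of the component, and $D\mapsto D\xi$ is injective. Put $\eta=\xi^{(p)}$ and $\psi=\xi+t\eta$, and extend derivations to $K(t)$ by $Dt=0$. Thus $D\psi=D\xi$.

At any closed point of the affine line over $K$ we can choose $g$ invertible over the local ring, and $D$ preserves that ring. So $\theta(\psi)$ is a polynomial in $t$, with constant term $\theta(\xi)$. In the same way $t^{-1}\theta(\psi)=\theta(\eta+t^{-1}\xi)$ is regular at infinity, with value $\theta(\eta)$. This value is zero, since for $\eta$ we can take $g$ with entries in $K^p$. Hence $\theta(\psi)=\theta(\xi)$. By \eqref{kks},
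\[\omega_\psi(D\xi,D'\xi)=\omega_\xi(D\xi,D'\xi)=:\omega(D,D').\]

Let $2\rho$ be the rank of $\omega$ on $T$, and let $\delta=\dim[\gl_r,\xi]=\dim[\gl_r,\eta]$. Since $T$ embeds in a symplectic space of dimension $\delta$, we have $2\dim T\leq\delta+2\rho$. Choose $u_1,\dots,u_\delta\in\gl_r(K)$ with $\det(\tr(\eta[u_i,u_j]))\ne0$, and $D_1,\dots,D_{2\rho}\in T$ on whose span $\omega$ is non-degenerate. Consider the Gram matrix of $\omega_\psi$ on the vectors $[u_i,\psi]$ and $D_j\xi$. Its mixed entries are $\pm\tr(u_iD_j\xi)$, which do not involve $t$. So the coefficient of $t^\delta$ in its determinant is non-zero. Therefore $\delta+2\rho\leq\dim[\gl_r,\psi]\leq r(r-1)$.
\end{proof}

\subsection{Restriction to $\h^\perp$}

\begin{lem}\label{dominant}
If $p$ is large in terms of $n$, the restrictions to $\h^\perp$ of the $d$ members of $\cF$ are algebraically independent.
\end{lem}

\begin{proof}
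It suffices to treat one pair of factors. Let $P_{\alpha,\beta}(x,y)$ be the sum of all words with $\alpha$ letters $x$ and $\beta$ letters $y$. Since $d\xi^{(p)}=0$, we have
\[d\phi_{i,j}=i\tr\big(P_{i-1-j,\,j}(\xi,\xi^{(p)})\,d\xi\big).\]
Let $\mathcal J(x,y)$ be the determinant of the following $(n+1)^2$ elements of $\gl_{n+1}$:
\begin{equation}\label{words}
P_{\alpha,\beta}(x,y)\quad(\alpha+\beta\leq n),\qquad \mathrm{diag}\big(P_{\alpha,\beta}(x^\flat,y^\flat),0\big)\quad(\alpha+\beta\leq n-1).
\end{equation}
It is a polynomial over $\Z$ that does not depend on $p$. Up to a unit, the Jacobian of our functions is $\mathcal J(\xi,\xi^{(p)})$. This is non-zero provided that $\mathcal J\not\equiv0\pmod p$ and $p>\deg\mathcal J$. So we need one pair $(x,y)$ over $\Q$ for which the matrices \eqref{words} span $\gl_{n+1}$.

On the space with basis $1,z,\dots,z^n$, let $x$ be multiplication by $z$, with $xz^n=0$, and let $y=d/dz$. Then $x^\flat,y^\flat$ are the same operators in degree at most $n-1$. Denote the two families in \eqref{words} by $P_{\alpha,\beta}$ and $P^\flat_{\alpha,\beta}$. Those with $\alpha-\beta=j$ shift degrees by $j$, and we show that they span all such operators. The operators $x$ and $y$ are adjoint for the diagonal form $\langle z^l,z^l\rangle=l!$, so we may assume $j\geq0$. An operator of shift $j$ is a vector indexed by $0\leq l\leq n-j$. Put $\beta_0=\lfloor(n-j)/2\rfloor$.

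The difference $P_{j+\beta,\beta}-P^\flat_{j+\beta,\beta}$ is available for $0\leq\beta\leq n-j-1-\beta_0$. It is the sum over the words that pass through $z^n$. Its $l$-th entry is zero for $l<n-j-\beta$ and positive for $l=n-j-\beta$. So these differences span the vectors supported on $l>\beta_0$.

If $l,\beta\leq\beta_0$, then $l+j+\beta\le n$, and no word of $P_{j+\beta,\beta}$ applied to $z^l$ meets the truncation. Each word contributes a monic polynomial in $l$ of degree $\beta$. So the $l$-th entry of $P_{j+\beta,\beta}$ is a polynomial in $l$ of degree exactly $\beta$. The square matrix of these entries is invertible, by Vandermonde.
\end{proof}

From now on $p$ is large enough for Lemma \ref{dominant}.

\section{SYMBOLS OF HECKE OPERATORS}\label{s:symbols}

In this section $\T\subset\Mat_a(\Lambda)$ is of Sen type. Let $M^*=\Lambda^a$ be the left module of row vectors, with basis $e_1,\dots,e_a$. The algebra $\T$ acts on it on the right. Put $\overline M^*=M^*/p=\Omega^a$. We extend $v$ to vectors by taking the minimum over the coordinates.

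\subsection{The closed fibre}\label{s:fibre}

\begin{prop}\label{fibre}
The $\Omega$-module $M^*/M^*\m_\T$ has dimension at most $N$.
\end{prop}

\begin{proof}
Let $I=(y_1,\dots,y_q)$. The module $\bigoplus M^*I^j$ is finitely generated over a polynomial ring over $\Lambda$. So there is $C$ with $M^*I^j\cap pM^*\subset pM^*I^{j-C}$ for all $j\geq C$. Fix an integer $\kappa>C$ and put
\[Y_+=\sum_{i\geq1}p^{-i}M^*I^{\kappa i},\qquad Y=M^*+Y_+.\]
We claim that $M^*\cap Y_+\subset M^*I$. Suppose that $x=\sum_{i=1}^lp^{-i}x_i$ lies in $M^*$, with $x_i\in M^*I^{\kappa i}$. Then $x_l\in pM^*$, hence $x_l\in pM^*I^{\kappa l-C}$. If $l>1$ we absorb the last term in the previous one, and if $l=1$ we get $x\in M^*I$. This proves the claim. It follows that $M^*/M^*\m_\T$ is a quotient of $Y/p$.

The module $Y$ is generated by the $e_l$ over $\Lambda$ and the operators $y^\alpha/p$ with $|\alpha|=\kappa$. Give these operators weight zero, so that $\Fil Y$ is the $\n$-adic filtration. Apply Lemma \ref{stable} with $A=A_\nu$.

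Let $c=c_i$ be a Casimir element. We have $Yy^\alpha\subset p^{\lfloor|\alpha|/\kappa\rfloor}Y$ for all $\alpha$, and $\Phi_c$ converges on the open unit polydisc. So there is $C_0$, independent of $A$, such that all partial sums of $\Phi_c(y)$ map $e_l$ into $p^{-C_0}Y\subset\Fil_A^{-C_0A}$. By \eqref{identity}, a long enough partial sum maps $e_l$ to an element of $\Fil_A^{w_A(c)}$ whose class is $\sigma_A(c)e_l$. For large $\nu$ we have $w_A(c)<-C_0A$, by \eqref{symbol}. Hence $\sigma_A(c)$ kills the class of each $e_l$, and so it kills $\gr(Y/p)[\varepsilon^{\pm1}]$.

Comparing powers of $\varepsilon$ in \eqref{symbol}, we see that every $\phi_{i,j}$ is nilpotent on $\gr(Y/p)$, and therefore on $\gr(M^*/M^*\m_\T)$. As $p>n+1$, the pencil $\xi+t\xi^{(p)}$ of each factor is nilpotent on $\Ch(M^*/M^*\m_\T)$. Lemma \ref{cone} bounds the dimension by $f\big(\binom n2+\binom{n+1}2\big)=N$.
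\end{proof}

\subsection{A system of parameters}

\begin{lem}\label{parameters}
There are $t_1,\dots,t_d\in\m_\T$ and a constant $C_1$ with the following property. Let $R=k[T_1,\dots,T_d]$ act on $\overline M^*$ through the $t_i$. Then
\begin{equation}\label{izumi}
v(xQ)\leq v(x)+C_1\deg Q\qquad(0\ne x\in\overline M^*,\ 0\neq Q\in R).
\end{equation}
\end{lem}

\begin{proof}
Let $Y$ be a $\T$-equivariant quotient of $\overline M^*$, of dimension $e>N$. Modulo the modules of dimension less than $e$, it has finite length. Take a maximal chain of $\T$-stable subobjects in this quotient category. On each successive quotient, an element of $\T$ is either zero or invertible, so the annihilator is a prime ideal. If one of these primes were $\m_\T$, Fitting's lemma for $y_1,\dots,y_q$ would give a non-zero direct summand on which $\m_\T$ is nilpotent. Then $Y/Y\m_\T$ would have dimension $e$, contrary to Proposition \ref{fibre}. By prime avoidance there is $t\in\m_\T$ with $\dim Y/Yt<e$.

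As $s-d=N$, we can thus choose $t_1,\dots,t_d$ so that $\overline M^*/\overline M^*(t_1,\dots,t_d)$ has dimension at most $N$. By \eqref{nilp}, the $R$-module $Y_j=\overline M^*/\n^j\overline M^*$ is killed by $(T_1,\dots,T_d)^{aj}$. By Nakayama's lemma it has $O(j^N)$ generators. The quotient of $R$ by $Q$ and $(T_1,\dots,T_d)^{aj}$ has dimension at most $(aj)^{d-1}\deg Q$. Hence
\[\dim_k\ker(Q\mid Y_j)=\dim_kY_j/Y_jQ\leq Cj^{s-1}\deg Q.\]
Suppose that $v(xQ)\geq v(x)+h$. The elements $\delta x$ with $v(\delta)\geq j-v(x)-h$ give a subspace of this kernel of dimension $(h+o(1))j^{s-1}/(s-1)!$. Letting $j\to\infty$, we get $h\leq(s-1)!\,C\deg Q$.
\end{proof}

\subsection{Slope decomposition}
Let $\cD$ be the completion, for $v$, of the skew field of fractions of $\Omega$. Its graded ring is obtained from $S$ by inverting the non-zero homogeneous elements. Let $\mathbb L$ be an algebraic closure of $k(\xi)$. The bound \eqref{izumi} extends to $\cD^a$, on which every non-zero element of $R$ is invertible. Decompose $\cD^a$ into indecomposable $(\cD,R)$-bimodules, and fix one summand $U$.

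A \emph{norm} on $U$ will mean an ultrametric order function $w$, with values in a discrete subgroup of $\Q$, such that $w(\delta x)=v(\delta)+w(x)$ and $w-v$ is bounded on $U\smallsetminus\{0\}$. Then $\gr U$ is free over $\gr\cD$ of rank $\dim_\cD U$. We say that $Q$ has \emph{weight at least} $t$ if $w(xQ)\geq w(x)+t$ for all $x$.

\begin{lem}\label{slopes}
For $0\ne Q\in R$ there is $\lambda(Q)\in\Q$ such that $v(xQ^j)-v(x)-j\lambda(Q)$ is bounded, uniformly in $0\ne x\in U$ and $j\geq0$. The function $\lambda$ is a valuation on $R$, and $0\leq\lambda(Q)\leq C_1\deg Q$. If $Q$ has weight at least $\lambda(Q)$ for some norm, then the induced endomorphism $\sigma(Q)$ of $\gr U$, of degree $\lambda(Q)$, is invertible.
\end{lem}

\begin{proof}
The $\cD$-space generated by the $xQ^j$ has a basis $x,\dots,xQ^{h-1}$, with a relation $xQ^h=\sum_{j<h}\delta_jxQ^j$. Put $\lambda_x=\min_jv(\delta_j)/(h-j)$, and declare the basis orthogonal, with $xQ^j$ of order $j\lambda_x$. Then $Q$ has weight at least $\lambda_x$ on this subspace. Its symbol is a companion matrix that is not nilpotent.

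Let $\lambda=i/e$ be the least $\lambda_x$ as $x$ runs through a basis of $U$. Choose $\varpi\in\cD$ with $v(\varpi)=1$. The powers of the semilinear bijection $\varphi(x)=\varpi^{-i}xQ^e$ are bounded and do not tend to zero. Take a $\varphi$-stable lattice, and apply Fitting's lemma to it modulo each power of $\varpi$. We obtain $U=U'\oplus U''$, where $\varphi$ is bijective on a lattice of $U'$ and topologically nilpotent on $U''$. Here $U'$ is the set of $x$ for which the $\varphi^{-j}x$ are bounded, and $U''$ is the set of $x$ for which $\varphi^jx\to0$. So both are stable under $R$. Since $U'\neq0$, we have $U=U'$. This is the first assertion, with $\lambda(Q)=\lambda$.

Multiplicativity of $\lambda$ follows, and so do its bounds, by \eqref{izumi}. Given $F_1,\dots,F_q\in R\smallsetminus\{0\}$, the function $\inf_\alpha\big(v(xF^\alpha)-\sum\alpha_i\lambda(F_i)\big)$ is a norm for which each $F_i$ has weight at least $\lambda(F_i)$. This gives the ultrametric inequality for $\lambda$. In the last assertion, $\varphi$ maps each lattice $\{w\geq t\}$ into itself. It maps it onto itself, because the negative powers of $\varphi$ are bounded. So $\sigma(Q)^e$ is bijective.
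\end{proof}

\subsection{Algebraicity of symbols}

\begin{prop}\label{algebraic}
Let $0\ne Q\in R$. There is a norm on $U$ for which $Q$ has weight at least $\lambda(Q)$, and all eigenvalues of $\sigma(Q)$ on $\mathbb L\otimes_{\gr\cD}\gr U$ are algebraic over $k(\cF)$.
\end{prop}

\begin{proof}
Let $L$ be a large integer. Let $F_1,\dots,F_q$ be a basis of the polynomials of degree at most $L$ in $R$, adapted to the filtration by $\lambda$. Thus $q=\binom{L+d}d$. Put $F_0=Q$ and $\lambda_i=\lambda(F_i)$. We write $e_l$ also for the projection of $e_l$ to $U$. Let $\Fil^tU$ be the additive span of the elements $\delta e_lF^\alpha$ with $v(\delta)+\sum\alpha_i\lambda_i\geq t$. By Lemma \ref{slopes} this defines a norm. Each $F_i$ has weight at least $\lambda_i$. With $Z_i$ acting by $\sigma(F_i)$, the module $\gr U$ is generated over $\gr\cD[Z_0,\dots,Z_q]$ by the classes $\bar e_l$ of the $e_l$ in degree zero.

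Let $\zeta_0$ be an eigenvalue of $\sigma(Q)$. Extend it to a joint eigenvalue $(\zeta_0,\dots,\zeta_q)$ of the commuting operators $\sigma(F_i)$. Let $\mathfrak P$ be the kernel of the map $S[Z]\to\mathbb L$ with $Z_i\mapsto\zeta_i$. It is a minimal prime of the support of $\gr U$. So it is homogeneous, and it contains the annihilator of some $\bar e_l$.

\emph{Step 1: $d$ of the elements $\zeta_1,\dots,\zeta_q$ are algebraically independent.} Put $B=S[Z]/\mathfrak P$. It is a graded quotient of $S[Z]\bar e_l$, whose homogeneous elements are classes of elements of the image of $\overline M^*$. Therefore
\begin{equation}\label{growth}
\dim_kB_{\leq t}\leq\dim_k\overline M^*/\n^{\lfloor t\rfloor+1}\overline M^*\leq a(t+1)^s.
\end{equation}
Take a non-zero linear combination of those $F_1,\dots,F_q$ that have a given value of $\lambda$. It has the same value of $\lambda$, so its symbol is invertible. Hence $\zeta_1,\dots,\zeta_q$ are linearly independent over $k$. Their degrees are at most $C_1L$. Suppose that they generate a field of transcendence degree $\tau$. Then $s-\tau$ of the variables $\xi$ are algebraically independent over that field, and
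\[\dim_kB_{\leq(C_1+1)L}\geq\binom{L+d}d\binom{L+s-\tau}{s-\tau}.\]
For $L$ large, \eqref{growth} forces $\tau\geq d$. Renumber so that $\zeta_1,\dots,\zeta_d$ are independent. Let $\mathbb L_0$ be the algebraic closure of $k(\zeta_1,\dots,\zeta_d)$ in $\mathbb L$.

\emph{Step 2: $\zeta_0\in\mathbb L_0$.} The $d+1$ elements $F_0,\dots,F_d$ of $R$ satisfy a polynomial relation over $k$. Its part of lowest weight is a non-trivial relation among $\zeta_0,\dots,\zeta_d$.

\emph{Step 3: $\cF\subset\mathbb L_0$.} Lift the $F_i$ to $\T$, and let $Z_i$ act on $M^*$ by the lift of $F_i$, with weight $\lambda_i$. Apply Lemma \ref{stable} to $Y=M^*$, with a large $A=A_\nu$. The projection to $U$ induces an $S[Z]$-linear map $\gr\overline M^*\to\gr U$ that sends generators to generators. So the annihilator of $\gr_A(M^*[1/p])$ is contained in $\mathfrak P[\varepsilon^{\pm1}]$.

Let $c$ be a Casimir element. Take a long partial sum of $\Phi_c(y)$, and multiply it by a large power $p^h$. By \eqref{identity} we obtain $F_*\in\T$ that has non-negative weight for $\Fil_A$, and whose symbol on $\gr_A(M^*[1/p])$ is multiplication by $\gamma=\varepsilon^h\sigma_A(c)$. Indeed this holds on the generators $e_l$, and $F_*$ commutes with $\Lambda[Z]$.

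Suppose that $\gamma$ is transcendental over $\mathbb L_0(\varepsilon)$. Let $\Psi$ be a polynomial over $\cO$ in $d+1$ variables, of degree at most $L'$, not divisible by $p$. Give $p$ the weight $A$, and give the variables the weights of $F_*,F_1,\dots,F_d$. The part of $\Psi$ of lowest weight has weight at most $CL'$. Its symbol is a non-zero polynomial in $\varepsilon,\gamma,Z_1,\dots,Z_d$. By our supposition this does not lie in $\mathfrak P[\varepsilon^{\pm1}]$, so it does not kill the classes of all the $e_l$. Since $\n^jM^*\subset\Fil_A^j$, we conclude that
\begin{equation}\label{notsmall}
\Psi(F_*,F_1,\dots,F_d)\notin\Mat_a(\n^j)\qquad\text{for }j>CL',
\end{equation}
where $C$ depends neither on $\Psi$ nor on $L'$.

On the other hand, $G$ has rank $d-N$ and has $N$ positive roots. So it has $O(\kappa^{d-N})$ irreducible polynomial representations $W$ of degree at most $\kappa$, each of dimension $O(\kappa^N)$. By Definition \ref{sen}(1), the image of $\T$ in the endomorphisms of the sum of these $W^a$ has rank $O(\kappa^d)$. Take $\kappa=\lfloor(L')^{1+1/(2d)}\rfloor$ with $L'$ large. This rank is then smaller than $\binom{L'+d+1}{d+1}$. So for some $\Psi$ as above, $\Psi(F_*,F_1,\dots,F_d)$ kills all these $W^a$. By Lemma \ref{small}$(a)$ it lies in $\Mat_a(\n^{\lceil\kappa/2\rceil})$. This contradicts \eqref{notsmall}.

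Thus $\gamma$ is algebraic over $\mathbb L_0(\varepsilon)$, which is algebraically closed in $\mathbb L(\varepsilon)$. So the coefficients of the Laurent polynomial $\gamma$ lie in $\mathbb L_0$. By \eqref{symbol}, every $\phi_{i,j}$ lies in $\mathbb L_0$.

Finally, $k(\cF)$ has transcendence degree $d$ by Lemma \ref{dominant}. So $\mathbb L_0$ is algebraic over it, and Step 2 completes the proof.
\end{proof}

\subsection{The estimate on coinvariants}
The algebra $\T$ acts on the left on the column vectors $(\Omega/\Omega I_H)^a$. Write $\ord$ for the $\n$-adic order on this module.

\begin{thm}\label{estimate}
Let $t_1,\dots,t_d$ and $C_1$ be as in Lemma \ref{parameters}. For all non-zero $u\in(\Omega/\Omega I_H)^a$ and all non-zero $Q\in R$,
\[\ord(Qu)\leq\ord(u)+C_1\deg Q.\]
\end{thm}

\begin{proof}
We use the determinant of Sato and Kashiwara \cite{SK}, and recall what is needed. Let
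\[\Det:\GL_a(\cD)\longrightarrow k(\xi)^\times\]
be the symbol of the Dieudonn\'e determinant. On each summand $U$, take the norm of Proposition \ref{algebraic} and lift a homogeneous basis of $\gr U$. Gaussian elimination for the invertible matrix $\sigma(Q)$ lifts to $\cD$. So $\Det Q=\prod_U\det\sigma(Q)$, and this is algebraic over $k(\cF)$.

Let $\pi\in S$ be irreducible and homogeneous. For a matrix $P\in\Mat_a(\Omega)$ that is not a zero divisor, let $\chi_\pi(P)$ be the length of $\gr(\Omega^a/\Omega^aP)$ at the prime $(\pi)$. This is additive in products. The matrices $P$ form an Ore set, so $\chi_\pi$ extends to a homomorphism on $\GL_a$ of the skew field of fractions of $\Omega$. It factors through the Dieudonn\'e determinant. On diagonal matrices it equals the order of $\Det$ along $\pi$, so it does so always. It follows that $\Det Q$ is a polynomial, and that its zero set is the union of the components of codimension one of $\Ch(Y)$, where $Y=\Omega^a/\Omega^aQ$.

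There are no other components. Indeed, put $Y'=\mathrm{Ext}^1_\Omega(Y,\Omega)=\Omega^a/Q\Omega^a$. For suitable good filtrations, $\gr Y'$ is a subquotient of $\mathrm{Ext}^1_S(\gr Y,S)$ (see \cite[Chapter III]{LvO}), and the latter module is supported on the components of codimension one. In the same way $\Ch(Y)\subset\Ch(Y')$, because $Y=\mathrm{Ext}^1_\Omega(Y',\Omega)$. Hence $\Ch(Y)=\{\Det Q=0\}$.

The polynomial $\Det Q$ satisfies an equation over $k[\cF]$ with non-zero constant term, and it divides this term in $S$. By Lemma \ref{dominant} that term does not vanish identically on $\h^\perp$. So $\h^\perp\not\subset\Ch(Y)$.

Choose $l$ with $\ord(u_l)=\ord(u)$, and consider the submodule of $Y$ generated by $e_l$. Its characteristic variety does not contain $\h^\perp$ either. So there are $\delta\in\Omega$, whose symbol is non-zero on $\h^\perp$, and a row vector $x$ with $xQ=\delta e_l$. Then $x\cdot Qu=\delta u_l$. The ring \eqref{hperp} is a domain, so
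\[v(x)+\ord(Qu)\leq\ord(\delta u_l)=v(\delta)+\ord(u).\]
Finally $v(\delta)\leq v(x)+C_1\deg Q$ by \eqref{izumi}.
\end{proof}

\section{DIAGONAL CYCLES IN THE TOWER}\label{s:cycles}

We now assume the hypotheses of Theorem \ref{B}. Put $\Gamma=\mathrm{Gal}(\overline F/F)$.

\subsection{Completed homology}
The complexes $R\Gamma(X_{m,\overline F},\cO(n))_\m$ are perfect over $\cO[K_1/K_m]$ and compatible with derived coinvariants; see \cite[\S2]{GN}. By (G1) and Nakayama's lemma, the limit $M=\varprojlim M_m$ under the trace maps is a free right $\Lambda$-module of finite rank $a$. Its coinvariants under an open subgroup of $K_1$ are the $\m$-part of the middle cohomology at that level. Likewise $M\otimes_\Lambda W$ is the $\m$-part of the middle cohomology of $X_1$ with coefficients in an algebraic representation $W$. We identify $M$ with the column vectors $\Lambda^a$.

Let $\T\subset\Mat_a(\Lambda)$ be the closed $\cO$-algebra generated by the Hecke operators at the good places that split in $F/F^+$.

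\begin{lem}\label{issen}
The algebra $\T$ is of Sen type.
\end{lem}

\begin{proof}
By Matsushima's formula, $\T$ acts diagonalizably on $M\otimes_\Lambda W=W^a$. By base change \cite{Lab,Shin} and \cite{CH}, each eigensystem $\theta$ has a pair of Galois representations, of dimensions $n$ and $n+1$. Their Frobenius polynomials at split places are the Hecke polynomials. Their Hodge--Tate weights are the infinitesimal character of $W$, up to a sign and a shift that do not depend on $W$.

Let $\mathcal R$ be the completed tensor product of the universal deformation rings of the two residual determinants, with ramification restricted to $p$ and the bad primes. It is a complete Noetherian local $\cO$-algebra with residue field $k$ \cite{Ch}. The $\theta$ define maps from $\mathcal R$ and from $\T$ to $\prod_\theta\overline\Q_p$. The second is injective by Lemma \ref{small}$(b)$. By Chebotarev's theorem the two maps have the same compact image. So $\T$ is a quotient of $\mathcal R$, and hence of a power series ring.

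By \cite[Theorem 1.1]{PQ}, which extends \cite{DPS} to pseudocharacters, the symmetric polynomials in the Sen weights are rigid analytic functions on the generic fibre of $\mathcal R$. This fibre is closed in an open unit polydisc, so these functions extend to the polydisc. This gives the series $\Phi_c$.
\end{proof}

By (G2), every $\Pi$ occurring in $M_m$ is cuspidal, and $\rho_{\Pi_n}\otimes\rho_{\Pi_{n+1}}$ has absolutely irreducible reduction. We use the following consequence of \cite[Proposition 3.2.11]{LTXZZ} and the K\"unneth formula.
\begin{itemize}
\item[$(*)$] Every irreducible constituent of the $\Gamma$-module $M_m[\Pi]$ is $(\rho_{\Pi_n}\otimes\rho_{\Pi_{n+1}})(n)$, up to conjugation by $\mathrm{Gal}(F/F^+)$.
\end{itemize}
In particular $M_m/p$ has no trivial constituent, and $H^1(F,M_m)$ is torsion free.

\subsection{From Galois cohomology to coinvariants}

\begin{lem}\label{evaluation}
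Let $Y$ run through the compact $\Gamma$-equivariant subquotients of $M$. There are maps $\ev_\gamma:H^1(F,Y)\to Y$, for $\gamma\in\Gamma$, that commute with all continuous $\Gamma$-equivariant linear maps and have no common kernel.
\end{lem}

\begin{proof}
By $(*)$ there is $y\in\cO[\Gamma]$ that has augmentation $1$ modulo $p$ and is nilpotent on $M_1/p=M/M\n$. The idempotent $\epsilon=\lim y^{j!}\in\cO[[\Gamma]]$ has augmentation $1$ and kills $M$.

A continuous cocycle $z$ with values in $Y$ extends to an $\cO[[\Gamma]]$-linear map $\tilde z$ on the augmentation ideal, by $\tilde z(\gamma-1)=z(\gamma)$. Put $\ev_\gamma(z)=\tilde z((\gamma-1)\epsilon)$. This vanishes on coboundaries, because $\epsilon Y=0$. Moreover
\[z(\gamma)=\ev_\gamma(z)+(\gamma-1)\tilde z(1-\epsilon).\]
So $z$ is a coboundary if all the $\ev_\gamma(z)$ vanish.
\end{proof}

\begin{prop}\label{cyclic}
There are $\gamma\in\Gamma$ and $c>0$ such that, for all large $m$, the element $u_m=\ev_\gamma(\AJ_\m(\Delta_m))\in M_m$ is fixed by $J_1$ and generates a $\T$-module of $\cO$-rank at least $c\,p^{md}$.
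\end{prop}

\begin{proof}
The push-forward of $\Delta_1$ to $X_0$ is a non-zero multiple of $\Delta_0$, and $H^1(F,M_0)$ is torsion free. So we may assume that $m_0\geq1$.

We form a trace compatible family in the usual way; compare \cite{Loe}. The Shimura variety of $H$ of level $K_H^pJ_1$ maps to $X_m/J_1$ for every $m\geq1$. This defines cycles $\Delta'_m$ that are compatible under push-forward. The pull-back of $\Delta'_m$ to $X_m$ is $\Delta_m$, because the covers on both sides have group $J_1/J_m$. Hence $\AJ_\m(\Delta'_{m_0})\neq0$. By Lemma \ref{evaluation}, for some $\gamma$ the element
\[u=\big(\ev_\gamma\AJ_\m(\Delta'_m)\big)_m\in\varprojlim(M_m)_{J_1}=(\Lambda/\Lambda I_H)^a\]
is non-zero. Divide it by the largest possible power of $p$, and let $\bar u\ne0$ be the reduction modulo $p$.

The kernel of $\Omega\to k[K_1/K_m]$ lies in $\n^{p^{m-1}}\Omega$. Suppose that $\ord(\bar u)+C_1L<p^{m-1}$. By Theorem \ref{estimate}, the elements $t^\alpha\bar u$ with $|\alpha|\leq L$ are linearly independent in $(M_m)_{J_1}/p$. The module $(M_m)_{J_1}$ is free over $\cO$, so the image of $\T u$ in it has rank at least $\binom{L+d}d$. For the largest allowed $L$ this is at least $c\,p^{md}$. Pull-back embeds $(M_m)_{J_1}$ in $M_m^{J_1}$ and carries the image of $u$ to $u_m$.
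\end{proof}

\subsection{Translates by $K_1$}

\begin{lem}\label{translates}
For each $c>0$ there is $c'>0$ with the following property. If $m$ is large and $Y\subset\overline\Q_p[K_1/K_m]^a$ is a subspace of $J_1$-fixed vectors with $\dim Y\geq c\,p^{md}$, then the $K_1$-module generated by $Y$ has dimension at least $c'p^{ms}$.
\end{lem}

\begin{proof}
We use the orbit method for uniform groups \cite{BoS}, and identify $\g$ with its dual by the trace form. The irreducible representations $\tau$ of $K_1/K_m$ correspond to the $K_1$-orbits $\Theta$ in $\g(\Z/p^{m-1})$. The character of $\tau$, composed with $\exp$, is $|\Theta|^{-1/2}$ times the sum of the additive characters in $\Theta$. So
\[\dim\tau=|\Theta|^{1/2},\qquad\dim\tau\cdot\dim\tau^{J_1}=|\Theta\cap\h^\perp|.\]
Here $\h^\perp$ is again given by $x'=-x^\flat$ in each pair of factors.

Let $\mathrm{Res}$ be the product, over these pairs $(x',x)$, of the resultants of the characteristic polynomials of $-x'$ and $x$. It is $G$-invariant. It is non-zero on $\h^\perp$, as one sees by taking for $x$ a cyclic permutation matrix. Call $\tau$ \emph{good} if $\mathrm{Res}\not\equiv0\pmod{p^j}$ on $\Theta$. The measure of the subset of $\h^\perp(\Z_p)$ on which $p^j$ divides $\mathrm{Res}$ tends to zero as $j\to\infty$. So we can fix $j$ such that, for $m>j$, the $J_1$-fixed vectors in the isotypic components that are not good have dimension at most $\frac c2p^{md}$. The projection $Y'$ of $Y$ to the good components then has dimension at least $\frac c2p^{md}$. It lies in the module generated by $Y$.

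Let $\eta\in\h^\perp$ with $\mathrm{Res}(\eta)\neq0$. In each pair of factors, the last basis vector is cyclic for $x$. Otherwise a left eigenvector of $x$ would kill it, and $x$ and $x^\flat$ would share an eigenvalue. An element of $\h$ kills this vector, so it is zero if it commutes with $\eta$. By duality, the map $K_1\to\h^*$, $g\mapsto(g\eta)|_\h$, is a submersion at $g=1$.

The subset of $\g(\Z_p)$ on which $\mathrm{Res}\not\equiv0\pmod{p^j}$ is compact and $K_1$-stable. For $\eta$ in this subset, the same map is therefore a submersion at each of its zeros. By the implicit function theorem and compactness, the set of $g$ with $(g\eta)|_\h\equiv0\pmod{p^{m-1}}$ has measure at most $Cp^{-mN}$, uniformly in $\eta$. For good $\tau$ this means
\[\frac{\dim\tau^{J_1}}{\dim\tau}=\frac{|\Theta\cap\h^\perp|}{|\Theta|}\leq Cp^{-mN}.\]
So the module generated by $Y'$ has dimension at least $C^{-1}p^{mN}\dim Y'$.
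\end{proof}

\subsection{Proof of Theorem \ref{B}}
The algebra $\T$ acts on $M_m[\Pi]$ by a character, and distinct $\Pi$ give distinct characters. So the rank of $\T u_m$ is the number of $\Pi$ at which $u_m$ has a non-zero component. All these $\Pi$ lie in $\mathcal N_m$, because $\ev_\gamma$ commutes with $\T$. Proposition \ref{cyclic} gives $(a)$.

The module $M_m$ is free of rank $a$ over $\cO[K_1/K_m]$. By Lemma \ref{translates}, the translates of $u_m$ under $\T$ and $K_1$ span a space of dimension at least $c'p^{ms}$. This space lies in $\bigoplus_{\Pi\in\mathcal N_m}M_m[\Pi]$. Lifting a triangulation of $X_1(\mathbb C)$ shows that $b(X_m)=O(p^{ms})$. This proves $(b)$.

The same space is the image under $\ev_\gamma$ of the span of the classes $\AJ_\m(tg\Delta_m)$, where $g\in K_1$ and $t$ runs through the Hecke operators with coefficients in $\Z$. So this span has dimension at least $c'p^{ms}$. By (G1) there is such an operator $t_0\notin\m$ that kills $H^{2n}(X_m(\mathbb C),\Z)$. The cycles $t_0tg\Delta_m$ are homologically trivial. Since $t_0$ is invertible on $M_m$, their classes span a space of the same dimension.

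It remains to see that $\AJ_\m$ kills a cycle $z$ that is algebraically trivial over $\overline F$. Over a finite extension $F'/F$, such a cycle is a sum of images of divisors of degree zero on curves $\mathcal C$ under correspondences. So the restriction of its class to $F'$ comes from the images of the spaces $H^1(\mathcal C_{\overline F},E(1))$ in $M_m[1/p]$. These images and their Galois conjugates span a subrepresentation with at most two distinct Hodge--Tate weights. By $(*)$, every constituent of $M_m[1/p]$ has $2n\geq4$ distinct Hodge--Tate weights. So the subrepresentation is zero. Restriction to $F'$ is injective on the torsion free group $H^1(F,M_m)$, and hence $\AJ_\m(z)=0$. This proves $(c)$. \qed

\section{EXISTENCE IN EVERY RANK}\label{s:exist}

In this section $F$ is Galois over $\Q$. Following \cite{LTXZZ}, a cuspidal representation of $\GL_r(\mathbb A_F)$ is \emph{relevant} if it is conjugate self-dual and cohomological for the trivial coefficient system. We now write $\Pi_0$ and $\Pi_1$ for the members of a pair whose ranks $n_0,n_1\in\{n,n+1\}$ are even and odd respectively. Fix a prime $\q$ of $F^+$ that has degree one, is inert in $F$, and lies over an odd prime unramified in $F$. Such primes exist by Chebotarev's theorem.

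\subsection{One non-zero class}

\begin{thm}[Liu--Tian--Xiao--Zhang--Zhu]\label{ltxzz}
Let $\Pi_0,\Pi_1$ be relevant. Assume that:
\begin{itemize}
\item[(i)] $\Pi_{0,\q}$ is Steinberg, and $\Pi_{1,\q}$ is unramified with $1$ occurring exactly once in its Satake parameter;
\item[(ii)] each of $\Pi_0,\Pi_1$ is supercuspidal at some finite place;
\item[(iii)] $L(\frac12,\Pi_0\times\Pi_1)\ne0$.
\end{itemize}
Then, for all but finitely many primes of a suitable coefficient field, the maximal ideal $\m$ defined by $(\Pi_0,\Pi_1)$ has the following properties. It satisfies {\rm(G1)} for every $V$ and every level that is a product of levels for the two unitary groups. There are $V$, such a level $K^p$, and $K_H^p$, for which $\AJ_\m(\Delta_0)\neq0$.
\end{thm}

Here is where this is found in \cite{LTXZZ}. Hypotheses (i) and (ii) are those of Theorem 1.1.7 there, and they imply that almost all primes are admissible in the sense of \S8.1. Admissibility includes the vanishing of localized cohomology outside the middle degree, for all levels (condition (L7) and \S D.1). This gives (G1) by the K\"unneth formula. The last assertion is the first explicit reciprocity law of \S7.2, as applied in the proof of Theorem 1.1.5 in \S8.2; see also \cite[\S2]{Survey}. It shows that the image of $\AJ_\m(\Delta_0)$ in the cohomology of a finite quotient of $M_0$ is ramified at an auxiliary inert prime.

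\subsection{A pair with non-zero central value}
Fix a place $w$ of $F$ that is split over $F^+$, with residue field of order $q$. For $\alpha=0,1$, let $\chi_\alpha$ be a tame character of finite order of the Weil group of the unramified extension of $F_w$ of degree $n_\alpha$, whose restriction to inertia has order $q^{n_\alpha}-1$. Let $\sigma_\alpha$ be its induction to the Weil group of $F_w$.

On inertia, $\sigma_0\otimes\sigma_1$ is the sum of the conjugates of $\chi_0\chi_1$ under the first $n_0n_1$ powers of Frobenius. These are distinct. Indeed, if the $j$-th power fixes $\chi_0\chi_1$, then $\chi_\alpha^{q^j-1}$ has order dividing $q-1$ on inertia, and this forces $n_\alpha\mid j$. So $\sigma_0\otimes\sigma_1$ is irreducible. It stays absolutely irreducible modulo any prime $p\nmid q(q^n-1)(q^{n+1}-1)$.

\begin{lem}\label{globalize}
There are relevant $\Pi_0,\Pi_1$ that satisfy {\rm(i)} and {\rm(iii)}, and whose parameters at $w$ are unramified twists of $\sigma_0$ and $\sigma_1$.
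\end{lem}

\begin{proof}
Choose a tempered parameter at $\q$ whose base change is as in (i). By the local Gan--Gross--Prasad conjecture \cite{BP}, there are a local hermitian space of dimension $n$ and a representation $\pi_\q$ with this parameter that has a non-zero functional invariant under the diagonal subgroup. Choose a totally positive definite global hermitian space with this completion. Let $H^\circ\subset G^\circ$ be the corresponding groups over $F^+$.

Let $\Sigma$ consist of $\q$, the place below $w$, and the archimedean places. Let $\pi_w$ be the supercuspidal representation with parameter $(\sigma_0,\sigma_1)$. It is generic, hence also distinguished. Put $\pi_\Sigma=\pi_\q\otimes\pi_w\otimes1_\infty$. For a tempered distinguished representation, the integral of matrix coefficients over the subgroup is non-zero (\cite{BP}, \cite[\S6.4]{SV}). By the Plancherel formula \cite[\S6.2]{SV}, $\pi_\Sigma$ is therefore weakly contained in $L^2(H^\circ_\Sigma\backslash G^\circ_\Sigma)$.

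We now use the argument of Burger and Sarnak \cite{BS}, as in \cite[\S16]{SV}. Let $\varphi_\Sigma$ be a continuous function of compact support on $H^\circ_\Sigma\backslash G^\circ_\Sigma$. Multiply it by the characteristic function of the orbit of the base point under a small compact open subgroup away from $\Sigma$, and form the Poincar\'e series on $G^\circ(F^+)\backslash G^\circ(\mathbb A_{F^+})$. Only automorphic representations with a non-zero $H^\circ$-period occur in its spectral expansion. When the subgroup is small enough, unfolding shows that its matrix coefficient is a positive multiple of that of $\varphi_\Sigma$ on any given compact subset of $G^\circ_\Sigma$. So $\pi_\Sigma$ is a limit, in the Fell topology, of the $\Sigma$-components of automorphic representations $\pi'$ with a non-zero period.

If $\pi'_\Sigma$ is close enough to $\pi_\Sigma$, then $\pi'_\infty$ is trivial and $\pi'_w$ is an unramified twist of $\pi_w$. So the base change $(\Pi_0,\Pi_1)$ of $\pi'$ is cuspidal and relevant. It is tempered at $\q$ by \cite{Car}, and it is compatible with local base change by \cite{KMSW}. Hence $\pi'_\q$ is tempered. It then lies in the component of $\pi_\q$ in the tempered dual, with a nearby parameter, and (i) holds. The non-zero period gives (iii), by the Gan--Gross--Prasad conjecture in the stable case \cite{BLZZ}.
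\end{proof}

\subsection{Proof of Theorem \ref{A}}
Take $\Pi_0,\Pi_1$ as in Lemma \ref{globalize}. They satisfy (i), (ii) and (iii). Let $p$ be a large prime that splits completely in $F$ and is unramified in the coefficient field, and let $\m$ be the maximal ideal attached to a prime above $p$. By local-global compatibility at $w$ \cite{Car}, the tensor product of the two residual representations is absolutely irreducible already on the decomposition group at $w$. So (G2) holds. Theorem \ref{ltxzz} provides $V$, $K^p$ and $K_H^p$ for which (G1) holds and $\AJ_\m(\Delta_0)\neq0$. Now apply Theorem \ref{B}, and note that $\deg(X_m/X_0)\leq p^{ms}$. \qed

\end{document}
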